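\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{coro*}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Leg}{\mathcal{L}}
\newcommand{\uLeg}{\widetilde{\mathcal{L}}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\C}{\mathrm{Cont}_0}
\newcommand{\uC}{\widetilde{\mathrm{Cont}}_0}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Der}{\mathsf{D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\title[Unbounded distances without positive loops]{Unbounded invariant distances on spaces of Legendrians without positive loops}
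\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a Legendrian isotopy class contains a positive loop and its universal cover is orderable, then this cover admits an unbounded invariant distance, whether or not the loop comes from a loop of contactomorphisms. Using sheaves, we also construct such distances for classes with no positive loop at all. As a consequence we obtain closed contact manifolds without positive loops whose contactomorphism group carries a non-zero homogeneous quasimorphism, which answers a question of Arlove and Cant. We also show that orderability alone is not enough.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Throughout, $(M,\xi)$ is a cooriented contact manifold and $\Lambda_*\subset M$ is a closed connected Legendrian. We write $\Leg$ for the space of Legendrians isotopic to $\Lambda_*$, $\Pi:\uLeg\to\Leg$ for its universal cover, and $\tL_*\in\uLeg$ for the class of the constant path. The identity component $\C$ of the contactomorphism group acts transitively on $\Leg$, and its universal cover $\uC$ acts transitively on $\uLeg$. A distance is \emph{invariant} if the relevant group acts by isometries.

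For $x,y\in\uLeg$ we write $x\preceq y$ if a non-negative Legendrian isotopy lifts to a path from $x$ to $y$. The space $\uLeg$ is \emph{orderable} if $\preceq$ is antisymmetric. A distance or pseudo-distance $D$ on $\uLeg$ is \emph{compatible} if $x\preceq y\preceq z$ implies $D(x,y)\leq D(x,z)$.

The first unbounded invariant distances on $\uLeg$ and $\uC$ were found in the presence of a positive loop of contactomorphisms \cite{AA,CS,FPR}. Arlove \cite[Theorems 1.1 and 4.1]{Arl} weakened this requirement. He constructed an unbounded compatible invariant distance on $\uLeg$ under three hypotheses:
\begin{enumerate}[(i)]
\item $\uLeg$ is orderable;
\item $\Leg$ contains a positive loop;
\item this loop is induced by a loop of contactomorphisms.
\end{enumerate}
We examine each of them. The third can always be dropped.

\begin{thm}\label{thm:loop}
Suppose that $\Leg$ contains a positive loop. Then $\uLeg$ admits an unbounded compatible invariant distance if and only if it is orderable.
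\end{thm}

Remark \ref{rem:fibred} gives a class satisfying (i) and (ii) in which no positive loop satisfies (iii). The next two theorems show that (ii) is not necessary either. Here $N$ is a closed connected manifold of dimension $n\geq2$ and $M=S^*N$ is its cosphere bundle.

\begin{thm}\label{thm:hyp}
Let $\Lambda_*\subset S^*N$ be a component of the unit conormal bundle of a closed connected hypersurface $\Sigma$. Suppose that one of the following holds.
\begin{enumerate}[1.]
\item $\Sigma$ is embedded, cooriented and non-separating.
\item $N$ is hyperbolic and $\Sigma$ is immersed and totally geodesic, for instance any closed geodesic on a hyperbolic surface.
\end{enumerate}
Then $\uLeg$ admits an unbounded compatible invariant distance. In the second case $\Leg$ contains no positive loop, and $\Leg$ itself admits an unbounded invariant distance.
\end{thm}

\begin{thm}\label{thm:fibre}
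Suppose that $N$ is simply connected and that the algebra $H^*(N;\Q)$ is generated by one element. Let $\Lambda_*$ be a fibre of $S^*N$.
\begin{enumerate}[1.]
\item $\uLeg$ admits an unbounded compatible invariant distance, and $\uC$ carries a non-zero monotone homogeneous quasimorphism.
\item Suppose moreover that $H^*(N;\mathbb F_p)$ is not generated by one element for some prime $p$. Then neither $\Leg$ nor $\C$ contains a positive loop. Nevertheless $\Leg$ admits an unbounded invariant distance, and the quasimorphism descends to $\C$.
\end{enumerate}
\end{thm}

It was asked in \cite[Section 6]{Arl} and in \cite[Question 8]{AC} whether $\uC$ or $\C$ can have an unbounded conjugation invariant norm when $M$ has no positive loop of contactomorphisms. The answer is yes for both groups.

\begin{coro*}
The closed contact manifold $S^*(SU(3)/SO(3))$ has no positive loop of contactomorphisms. Its groups $\C$ and $\uC$ admit unbounded conjugation invariant norms and are not uniformly perfect.
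\end{coro*}

\begin{proof}[Proof of the Corollary]
The manifold $SU(3)/SO(3)$ is a simply connected rational homology $5$-sphere. Its mod $2$ cohomology is non-zero exactly in degrees $0,2,3,5$, so it is not generated by one element. By Theorem \ref{thm:fibre}, each of the two groups carries a non-zero homogeneous quasimorphism $\rho$. Such a map is conjugation invariant and bounded on commutators. If $c>0$ bounds its defect, then $g\mapsto|\rho(g)|+c$, for $g\neq\mathrm{id}$, defines the required norm.
\end{proof}

These results suggest that (i) alone might suffice. It does not.

\begin{thm}\label{thm:bounded}
In both of the following cases $\uLeg$ is orderable.
\begin{enumerate}[1.]
\item If $\Lambda_*$ is the zero-section of a $1$-jet bundle, then every invariant distance on $\uLeg$ is bounded.
\item If $\Lambda_*$ is a fibre of $S^*(N_1\times N_2)$, with $N_1,N_2$ closed, connected and of positive dimension, then every compatible invariant distance on $\uLeg$ is bounded.
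\end{enumerate}
\end{thm}

The second case includes the fibre of $S^*\mathbb T^n$ and applies to the oscillation distance of Colin and Sandon \cite{CS}. For closed $M$ we do not know whether the word ``compatible'' can be removed; see Section \ref{se:open}.

\subsection{Discussion}
Our distances are given by the formula of Fraser, Polterovich and Rosen \cite{FPR}, in the Legendrian form used in \cite{AA,Arl}. This formula counts how many iterates of a central element $\tau$ are needed to overtake a given Legendrian. The new point is that $\tau$ need not be a contact isotopy. In Theorem \ref{thm:loop} it is a deck transformation of $\uLeg$. In the next two theorems it acts only on the sheaves attached to Legendrians by Guillermou, Kashiwara and Schapira \cite{GKS}. There it is either a deck transformation of a cover of $N$, or the twist along the constant sheaf in the sense of Seidel--Thomas \cite{ST} and Huybrechts--Thomas \cite{HT}. The twist plays the role of the periodic geodesic flow of a sphere or projective space, whose sheaf kernels are computed in \cite{GKS,Arai}.

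Quasimorphisms on $\uC$ were constructed in \cite{Giv,BZ,GKPS} for certain manifolds with a periodic Reeb flow. The first closed manifolds for which $\C$ itself is unbounded are the hypertight prequantizations of Arlove and Cant \cite{AC}, which also have such a flow. We know of no earlier non-zero homogeneous quasimorphism on $\C$ for closed $M$. Ours is a translation number for an almost total order, in the spirit of \cite{BH}.

The absence of positive loops in our examples is not the new point. In Theorem \ref{thm:fibre} it is the contact Bott--Samelson theorem \cite{FLS,Dah}, and for Theorem \ref{thm:hyp} compare \cite{CCDR}. Our descent to $\C$ is a sheaf version of the Bott--Samelson argument and, like it, rests on a theorem of McCleary \cite{McC}.

\subsection{Organization of the paper}
Section \ref{se:prelim} collects what we need about positive loops and sheaves. Section \ref{se:gauge} contains the general construction and the proof of Theorem \ref{thm:loop}. Theorems \ref{thm:hyp}, \ref{thm:fibre} and \ref{thm:bounded} are proved in Sections \ref{se:hyp}, \ref{se:fibre} and \ref{se:bounded}. Section \ref{se:open} states what remains open.

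\section{Preliminaries}\label{se:prelim}

\subsection{Positive loops}
The relation $\preceq$ is reflexive, transitive and $\uC$-invariant. It fails to be antisymmetric exactly when $\Leg$ contains a contractible positive loop \cite[Proposition 4.7]{CN}. Non-negative contact isotopies similarly define a bi-invariant relation $\preceq$ on $\uC$ \cite{EP}, and $g\preceq h$ implies $g\tL_*\preceq h\tL_*$.

By transitivity of $\C$, any positive loop in $\Leg$ can be moved to a positive loop $(\Lambda^t)_{t\in\R/\Z}$ with $\Lambda^0=\Lambda_*$. Lift it to a path $(\tL^t)_{t\in\R}$ with $\tL^0=\tL_*$. Let $\sigma$ be the deck transformation of $\uLeg$ such that $\sigma\tL^t=\tL^{t+1}$.

\begin{lem}\label{lem:cofinal}
The map $\sigma$ is an automorphism of $(\uLeg,\preceq)$ which commutes with $\uC$. Every $x\in\uLeg$ satisfies $\sigma^{-j}\tL_*\preceq x\preceq\sigma^j\tL_*$ for all large $j$.
\end{lem}

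\begin{proof}
Deck transformations permute the lifts of a non-negative isotopy, so they preserve $\preceq$. Let $(g_t)$ be a path in $\uC$ starting at the identity. The paths $\sigma(g_tx)$ and $g_t(\sigma x)$ have the same origin and the same projection, so they coincide.

Write $x=g\tL_*$, with $g$ represented by an isotopy $(\psi_s)$. The isotopies
\[s\mapsto\psi_{1-s}(\Lambda^{js})\qquad\text{and}\qquad s\mapsto\psi_s(\Lambda^{j(s-1)})\]
lift to paths from $x$ to $\tL^j$ and from $\tL^{-j}$ to $x$. By compactness, a fixed contact form evaluated on their velocities is at least $jc-C$, where $c>0$ and $C$ do not depend on $j$. So they are positive for large $j$.
\end{proof}

\subsection{Sheaves}\label{se:sheaves}
Let $N$ be a closed connected Riemannian manifold of dimension $n\geq2$, let $M=S^*N$, and let $Q\to N$ be a connected covering. Let $\kk$ be a field or $\Z$. We write $\Der(Q)$ for the locally bounded derived category of sheaves of $\kk$-modules on $Q$, and $SS^\infty(F)\subset S^*Q$ for the microsupport of $F$ at infinity \cite{KS}. Its projection to $Q$ is the \emph{front} of $F$. Away from the front, the cohomology sheaves $\cH^q(F)$ are locally constant. If $U$ is open with smooth boundary, then $SS^\infty(\kk_U)$ is the outward conormal of $\partial U$.

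Represent $g\in\uC$ by an isotopy which is stationary near $t=0,1$, and extend it to $t\in\R$. It lifts to a homogeneous Hamiltonian isotopy $(\varphi_t)$ of $T^*Q\setminus0$, generated by a function $H_t$ which is homogeneous of degree one. For a closed conic set $A\subset T^*Q\setminus 0$, consider the objects $\cF\in\Der(Q\times\R)$ whose microsupport, off the zero-section, lies in
\[\{(\varphi_s(z);\,s,-H_s(\varphi_s(z)))\mid z\in A,\ s\in\R\}.\]
By \cite[Theorem 3.7, Proposition 3.12]{GKS}, for each $t$ the restriction $\cF\mapsto\cF_t$ is an equivalence from these objects to those of $\Der(Q)$ with microsupport in $\varphi_t(A)\cup0$.

Thus each $F\in\Der(Q)$ is the slice $\cF_0$ of a unique such $\cF$, called its \emph{movie}, and morphisms extend uniquely to movies. We put $gF:=\cF_1$. This is an exact autoequivalence of $\Der(Q)$, and up to isomorphism it depends only on $g$ \cite[Remark 3.9]{GKS}. We use the following properties. The first two follow from uniqueness and from the bound on the microsupport.
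\begin{enumerate}[(S1)]
\item We have $g\kk_Q\cong\kk_Q$, and $g(F\otimes L)\cong gF\otimes L$ if $L$ is bounded with locally constant cohomology sheaves. In particular $R\Gamma(Q;gF)\cong R\Gamma(Q;F)$. The functor $g$ commutes with deck transformations of $Q$ and with extension of scalars from $\Z$. The lift of a diffeotopy of $N$ acts by direct image.
\item If an open set $V\subset Q$ meets the front of no $\cF_t$, then $gF|_V\cong F|_V$.
\item If the $dt$-component of the microsupport of $\cF$ is non-positive, there is a continuation morphism $\cF_0\to\cF_1$. It is natural in $\cF$ and is the identity for constant families. It is the inverse of the restriction isomorphism $R\mathrm{pr}_{Q*}(\cF|_{Q\times[0,1]})\to\cF_0$, followed by restriction to $t=1$. See \cite[Proposition 4.8]{GKS} and \cite[Section 3]{Kuo}.
\item Let $Q=N$ be oriented, and let $g$ be the geodesic flow up to a small time $\varepsilon>0$. Then $gF=R\mathrm{pr}_{1!}(\kk_W[n]\otimes \mathrm{pr}_2^{-1}F)$, where $W=\{\dist<\varepsilon\}\subset N\times N$. See \cite[Example 3.10]{GKS} and \cite[Section 3.3]{PS}.
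\end{enumerate}

Let $\kk$ be a field. We denote by $X(Q)$ the collection of isomorphism classes of pairs $(F,u)$, where $u:F\to\kk_Q[n]$ is a morphism in $\Der(Q)$. Note that $(F,u)\cong(F,\lambda u)$ for $\lambda\in\kk^\times$. We write $(F,u)\leq(F',u')$ if $u=u'f$ for some $f:F\to F'$. By (S1), $\uC$ acts on $X(Q)$ and preserves this preorder.

\begin{lem}\label{lem:monotone}
Suppose that $SS^\infty(F)$ projects into $\Lambda_*$ and that $\tL_*\preceq g\tL_*$. Then $(F,u)\leq g(F,u)$.
\end{lem}

\begin{proof}
By the parametric Legendrian isotopy extension theorem, $g$ is represented by a contact isotopy which moves $\Lambda_*$ along a non-negative Legendrian isotopy. Then (S3) applies to the movie $\cF$ of $F$. Naturality of continuation, applied to the extension $\cF\to\kk_{Q\times\R}[n]$ of $u$, gives the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:loop}}\label{se:gauge}

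We first isolate the structure common to all our constructions. A \emph{gauge} for $\Lambda_*$ consists of a preordered set $(X,\leq)$ on which $\uC$ acts by automorphisms, an automorphism $\tau$ of $(X,\leq)$ commuting with $\uC$, and a point $o\in X$, such that:
\begin{enumerate}[(G1)]
\item $\tL_*\preceq g\tL_*$ implies $o\leq go$;
\item $o\leq\tau o$;
\item for every $g\in\uC$ there is $j\in\Z$ with $go\leq\tau^jo$;
\item for every $j\in\Z$ there is $g\in\uC$ with $go\not\leq\tau^jo$.
\end{enumerate}
Given a gauge, we put
\[\ell(g):=\inf\{j\in\Z\mid go\leq\tau^jo\},\qquad \delta(g\tL_*,h\tL_*):=\max\{\ell(g^{-1}h),\ell(h^{-1}g)\}.\]
We set $\ud(x,y):=\max\{\delta(x,y),1\}$ for $x\neq y$, and $\ud(x,x):=0$.

\begin{prop}\label{prop:gauge}
The map $\ell$ is integer valued, subadditive and unbounded. The space $\uLeg$ is orderable, and $\ud$ is an unbounded compatible invariant distance on it.
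\end{prop}

\begin{proof}
Suppose that $o\leq\tau^jo$ for some $j<0$. Then $\tau o\leq o$ by (G2), so $\tau^io\leq o$ for all $i\in\Z$. By (G3) we get $go\leq o$ for all $g$, which contradicts (G4). Hence $\ell(\mathrm{id})=0$.

If $go\leq\tau^io$ and $ho\leq\tau^jo$, then $gho\leq\tau^jgo\leq\tau^{i+j}o$. Taking $h=g^{-1}$ and using (G3), we see that $\ell(g)$ is finite and that $\ell(g)+\ell(g^{-1})\geq0$. The same inequality gives subadditivity, and (G4) gives unboundedness.

By (G1), $g\tL_*\preceq h\tL_*$ implies $go\leq ho$. Since $\ell(g^{-1}h)=\min\{j\mid ho\leq\tau^jgo\}$, the map $\delta$ is well defined. It is therefore an unbounded invariant pseudo-distance. If $f\tL_*\preceq g\tL_*\preceq h\tL_*$, then $\ell(g^{-1}f)\leq0$ and $\ell(f^{-1}g)\leq\ell(f^{-1}h)$. So $\delta$ is compatible.

If $\uLeg$ were not orderable, Lemma \ref{lem:cofinal} with $\sigma=\mathrm{id}$ would give $\tL_*\preceq x\preceq\tL_*$ for all $x$. Compatibility would then force $\delta=0$. So $\uLeg$ is orderable. In particular $x\preceq y\preceq z$ and $x\neq y$ imply $x\neq z$, and $\ud$ is compatible too.
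\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
If $D$ is a compatible distance and $x\preceq y\preceq x$, then $D(x,y)\leq D(x,x)=0$. So orderability is necessary.

Conversely, suppose that $\uLeg$ is orderable. Take $X=\uLeg$, $o=\tL_*$ and $\tau=\sigma$, the deck transformation of a positive loop. Properties (G1) and (G2) are clear, and (G3) follows from Lemma \ref{lem:cofinal}. If $\tL^{j+1}\preceq\tL^j$, antisymmetry makes the positive path $(\tL^t)_{j\leq t\leq j+1}$ constant, which is absurd. This proves (G4), and Proposition \ref{prop:gauge} applies.
\end{proof}

The next two propositions hold for any gauge and will be used later.

\begin{prop}\label{prop:descent}
If $\ud$ is bounded on $\Pi^{-1}(\Lambda_*)$, then $\Leg$ contains no positive loop and admits an unbounded invariant distance.
\end{prop}

\begin{proof}
Let $C$ be the diameter of $\Pi^{-1}(\Lambda_*)$. By invariance, it is the diameter of every fibre of $\Pi$. For $\Lambda\neq\Lambda'$, the supremum of $\ud$ over $\Pi^{-1}(\Lambda)\times\Pi^{-1}(\Lambda')$ is therefore finite. It defines an unbounded invariant distance on $\Leg$.

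If there were a positive loop, Lemma \ref{lem:cofinal} and compatibility would give, for any $x$ and large $j$,
\[\ud(\tL_*,x)\leq\ud(\tL_*,\sigma^{-j}\tL_*)+\ud(\sigma^{-j}\tL_*,\sigma^j\tL_*)\leq2C.\]
This contradicts the unboundedness of $\ud$.
\end{proof}

\begin{prop}\label{prop:qm}
Suppose that for all $g\in\uC$ and $j\in\Z$ we have $\tau^jo\leq go$ or $go\leq\tau^{j+1}o$. Then $|\ell(gh)-\ell(g)-\ell(h)|\leq2$, and $\bar\ell(g):=\lim_k\ell(g^k)/k$ is a non-zero monotone homogeneous quasimorphism.
\end{prop}

\begin{proof}
For $j=\ell(h)-2$ the second alternative fails for $h$, so $\tau^jo\leq ho$. Thus $\ell(h^{-1})\leq2-\ell(h)$, and
\[\ell(g)+\ell(h)\geq\ell(gh)\geq\ell(g)-\ell(h^{-1})\geq\ell(g)+\ell(h)-2.\]
The homogenization $\bar\ell$ is at bounded distance from $\ell$, so it is non-zero. If $g\preceq h$, then $g^k\preceq h^k$, and $\ell(g^k)\leq\ell(h^k)$ by (G1).
\end{proof}

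\section{Proof of Theorem \ref{thm:hyp}}\label{se:hyp}

In this section $\kk$ is any field and $Q$ carries the metric lifted from $N$. Theorem \ref{thm:hyp} will follow from a more general criterion.

\begin{prop}\label{prop:cover}
Let $U\subset Q$ be a non-empty proper open set with smooth boundary, whose outward conormal projects into $\Lambda_*$. Suppose that a deck transformation $\gamma$ satisfies $\dist(U,Q\setminus\gamma U)>0$. Let $o\in X(Q)$ be the natural morphism $\kk_U[n]\to\kk_Q[n]$. Then $(X(Q),\gamma_*,o)$ is a gauge.
\end{prop}

\begin{proof}
The map $\tau=\gamma_*$ commutes with $\uC$ by (S1). Lemma \ref{lem:monotone} gives (G1), and the inclusion $U\subset\gamma U$ gives (G2).

Let $go=(F,u)$. Since $N$ is compact, the lifted isotopy moves base points by at most some $C$. By (S2), $F$ vanishes outside the closed $C$-neighborhood of $U$. Put $\varepsilon=\dist(U,Q\setminus\gamma U)$. By induction, $\gamma^jU$ contains the open $j\varepsilon$-neighborhood of $U$. For $j\varepsilon>C$ we thus have $F=F\otimes\kk_{\gamma^jU}$, so $u$ factors through $\kk_{\gamma^jU}[n]$. This is (G3).

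Finally, given $j$, choose a diffeotopy of $N$ whose lift $(f_t)$ carries a point of $U$ out of $\gamma^jU$. It sends $o$ to $\kk_{f_1(U)}[n]\to\kk_Q[n]$. Looking at stalks, we see that this morphism does not factor through $\kk_{\gamma^jU}[n]$. This is (G4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
In the first case, let $Q$ be the infinite cyclic cover dual to $\Sigma$. A lift of $\Sigma$ cuts $Q$ into two components. Let $U$ be the one whose outward conormal projects to $\Lambda_*$. One of the two generators $\gamma$ of the deck group satisfies $\overline U\subset\gamma U$. Since $\partial U$ is compact, Propositions \ref{prop:cover} and \ref{prop:gauge} apply.

In the second case, let $Q=\mathbb H^n$, and let $U$ be a half-space whose outward conormal projects onto $\Lambda_*$. The pairs of fixed points of the elements of the cocompact lattice $\pi_1(N)$ are dense in $\partial\mathbb H^n\times\partial\mathbb H^n$. So some element has its repelling point in the interior of the ideal boundary of $U$, and its attracting point outside this ideal boundary. A large power $\gamma$ of it maps $Q\setminus U$ into a small neighborhood of the attracting point. Hence $\dist(U,Q\setminus\gamma U)>0$, and we again have a gauge.

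Now let $g$ be such that $\Pi(g\tL_*)=\Lambda_*$, and write $go=(F,u)$. The lifted isotopy takes the conormal of $U$ to a component of the preimage of $\Lambda_*$. So the front of $F$ lies in a hyperplane at finite Hausdorff distance from $\partial U$, which can only be $\partial U$. Thus $F$ has locally constant cohomology on the connected set $Q\setminus\overline U$. As it vanishes far from $U$, it vanishes on this whole set. Since $\overline U\subset\gamma U$, we get $\ell(g)\leq1$. The same holds for $g^{-1}$, and Proposition \ref{prop:descent} concludes the proof.
\end{proof}

\begin{rem}\label{rem:fibred}
Let $\Sigma$ be the fibre of a closed orientable hyperbolic $3$-manifold $N$ fibred over the circle. Moving the fibre around the circle gives a positive loop, and $\uLeg$ is orderable by the first case above. Suppose that some positive loop is induced by a loop of contactomorphisms, of class $g$. The orbits of the latter are central in $\pi_1(S^*N)=\pi_1(N)$, hence contractible, so it lifts to a loop on $S^*Q$. The argument just given yields $\ell(g^j)\leq1$ for all $j\in\Z$. By Lemma \ref{lem:cofinal} and (G1), $\ell$ would be bounded. So this class is covered by Theorem \ref{thm:loop} but not by \cite[Theorem 1.1]{Arl}.
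\end{rem}

\section{Proof of Theorem \ref{thm:fibre}}\label{se:fibre}

In this section $Q=N$ is simply connected and oriented, and $\Lambda_*$ is the fibre over $x\in N$. Unless stated otherwise, $\kk=\Q$. We write $H^*(N;\kk)=\kk[a]/(a^{m+1})$, where $a$ has degree $r\geq2$ and $n=mr$.

Let $X_0$ be the collection of isomorphism classes of objects $F\in\Der(N)$ with $R\Gamma(N;F)\cong\kk$. Verdier duality gives
\[\Hom(F,\kk_N[j])\cong H^{n-j}(N;F)^*.\]
So each $F\in X_0$ has a non-zero morphism $u:F\to\kk_N[n]$, unique up to a scalar. We thus regard $X_0$ as a $\uC$-invariant part of $X(N)$. For $F,F'\in X_0$, the relation $F\leq F'$ means that some morphism $F\to F'$ is non-zero on $H^0(N;\cdot)$. Our base point $o$ is the skyscraper sheaf $\kk_x$.

\subsection{The twist}
If $m=1$, put $E=\kk_N$ and $e=n$. If $m\geq2$, put $e=n+r-1$ and define $E$ by the distinguished triangle
\begin{equation}\label{eq:E}
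\kk_N[-r]\xrightarrow{\ a\ }\kk_N\longrightarrow E\xrightarrow{\ b\ }\kk_N[1-r].
\end{equation}
For every $F\in X_0$ the following hold.
\begin{enumerate}[(E1)]
\item $R\Gamma(N;E)\cong\kk\oplus\kk[-e]$. The cohomology sheaves of $E$ are constant and lie in degrees between $0$ and $e-n$.
\item $\Hom(E,F)$ and $\Hom(F,E[e])$ are one-dimensional, and their non-zero elements induce isomorphisms on $H^0(N;\cdot)$.
\item If $m\geq2$, then $\Hom(E,F[j])=0$ for $j\notin\{0,1-r\}$, and $\Hom(F,E[j])=0$ for $j\notin\{n,e\}$.
\end{enumerate}
This is clear for $m=1$. For $m\geq2$ it follows from the long exact sequences of \eqref{eq:E}, which identify $\Hom(E,F)$ with $H^0(N;F)$ and $\Hom(F,E[e])$ with $\Hom(F,\kk_N[n])$.

For $F\in X_0$, choose a non-zero morphism $s:E\to F$ and define $\tau F$ by the distinguished triangle
\begin{equation}\label{eq:twist}
F[e-1]\longrightarrow\tau F\xrightarrow{\ t\ }E[e]\xrightarrow{\ s[e]\ }F[e].
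\end{equation}

\begin{lem}\label{lem:twist}
The map $\tau$ is an automorphism of $(X_0,\leq)$ commuting with $\uC$. If $m\geq2$, then $\Hom(\tau F,\tau F[r])\cong\Hom(F,F[r])$.
\end{lem}

\begin{proof}
By (E1) and (E2), the isomorphism class of $\tau F$ is well defined, it lies in $X_0$, and $t\neq0$. Conversely, let $F'\in X_0$ and let $t:F'\to E[e]$ be non-zero. Then $F=\mathrm{Cone}(t)[-e]$ lies in $X_0$, and the induced morphism $E\to F$ is non-zero. This construction is inverse to $\tau$.

Let $f:F_1\to F_2$ be non-zero on $H^0$. We may take $s_2=fs_1$. Completing to a morphism of triangles gives $f':\tau F_1\to\tau F_2$ with $t_2f'=t_1$, so $f'$ is non-zero on $H^0$. Conversely, given such an $f'$, take $t_1=t_2f'$ and obtain $f$ with $fs_1=s_2$. Thus $F_1\leq F_2$ if and only if $\tau F_1\leq\tau F_2$.

Each $g\in\uC$ acts by an exact equivalence, and $gE\cong E$ by (S1). Hence $g\tau F\cong\tau gF$.

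Finally let $m\geq2$, so that $n\geq r+2$. Put $C=\tau F[1-e]$, the cone of $s$. By (E3), $\Hom(F,E[j])=0$ for $j=r,r+1$. Also $\Hom(E,C[j])$ vanishes unless $j\in\{e-1,n-1\}$, so it vanishes for $j=r-1,r$. The long exact sequences give
\[\Hom(F,F[r])\cong\Hom(F,C[r])\cong\Hom(C,C[r]).\qedhere\]
\end{proof}

\subsection{Comparison with the skyscraper sheaf}
For $F\in X_0$, let $u_x:F_x\to\kk[n]$ be the stalk of $u$ at $x$. It is non-zero exactly when it is non-zero on $H^{-n}$. Let $X\subset X_0$ be the set of all $\tau^jg\kk_x$, with $j\in\Z$ and $g\in\uC$. The next lemma shows that the preorder on $X$ is almost total.

\begin{lem}\label{lem:dichotomy}
Let $F\in X$. If $u_x\neq0$, then $\kk_x\leq F$. If $u_x=0$, then $F\leq\tau\kk_x$.
\end{lem}

\begin{proof}
If $u_x\neq0$, there are an open ball $B\ni x$ and a class in $H^{-n}(B;F)$ which $u$ maps to $1$. This class is a morphism $\kk_B[n]\to F$ over $\kk_N[n]$. Composing with the Gysin morphism $\kk_x\to\kk_B[n]$ gives $\kk_x\leq F$.

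Suppose that $u_x=0$. We claim that there is a non-zero morphism $v:F\to E[e]$ with $v_x=0$. For $m=1$ take $v=u$. For $m\geq2$, we have $\Hom(\kk_x,\kk_x[r])=0$, so $\Hom(F,F[r])=0$ by Lemma \ref{lem:twist}. The tensor product of \eqref{eq:E} with $F$ therefore splits. Let $w:F[1-r]\to F\otimes E$ be a section of $1\otimes b$, and let $v$ be the shift by $r-1$ of
\[F[1-r]\xrightarrow{\ w\ }F\otimes E\xrightarrow{\ u\otimes1\ }E[n].\]
Then $b[e]\circ v=\pm u$, so $v\neq0$. Moreover $v_x=0$ because $u_x=0$. This proves the claim.

A morphism to $\kk_x[e]$ is determined by its stalk at $x$. So the composite of $v$ with $E[e]\to\kk_x[e]$ vanishes. By the triangle \eqref{eq:twist} for $\kk_x$, the morphism $v$ lifts to $F\to\tau\kk_x$. This lift is non-zero on $H^0$ by (E2).
\end{proof}

The next lemma shows that $\ell$ is not bounded. It is an elementary instance of Kuo's description of wrapping \cite{Kuo}.

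\begin{lem}\label{lem:wrap}
For every $F\in X$ there is $g\in\uC$ such that $\kk_x\leq gF$.
\end{lem}

\begin{proof}
Let $g_\varepsilon$ be the geodesic flow of (S4), and put $F_j=g_\varepsilon^jF$. The stalk of $F_{j+1}$ at $y$ is $R\Gamma_c(B_\varepsilon(y);F_j)[n]$. Compactly supported cohomology of a sheaf on an $n$-manifold vanishes above degree $n$. So the $F_j$ are bounded above uniformly in $j$.

The Thom class of the diagonal $\Delta\subset W$ is a morphism $\kk_\Delta\to\kk_W[n]$, and it induces morphisms $c_j:F_j\to F_{j+1}$. Its image under $R\mathrm{pr}_{2!}$ is an isomorphism. By the projection formula, $c_j$ is an isomorphism on $R\Gamma(N;\cdot)$. We normalize the morphisms $u_j:F_j\to\kk_N[n]$ so that $u_{j+1}c_j=u_j$.

Let $B$ be a ball of radius $\varepsilon/2$. Over $B\times N$ the Thom class factors, by excision, through $\kk_{B\times B}[n]$. Hence $c_j|_B$ factors through the constant complex with stalk $R\Gamma_c(B;F_j)[n]$. It follows that the sheaves
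\[\cW^q:=\varinjlim_j\cH^q(F_j)\]
are locally constant, and so constant, since $N$ is simply connected.

On a compact space, sheaf cohomology commutes with filtered colimits. The hypercohomology spectral sequences of the $F_j$ thus give in the limit a spectral sequence with second page $H^i(N;\cW^q)$, $0\leq i\leq n$. It converges to $\varinjlim H^{i+q}(N;F_j)$, which is $\kk$ in degree $0$. Let $q$ be the largest index with $\cW^q\neq0$. The term $H^n(N;\cW^q)\cong\cW^q_x$ survives. Hence $q=-n$, and $H^n(N;\cW^{-n})\cong\varinjlim H^0(N;F_j)$.

By naturality, the morphism $\cW^{-n}\to\kk_N$ induced by the $u_j$ is non-zero on $H^n$. As both sheaves are constant, it is non-zero at $x$. So $(u_j)_x\neq0$ for large $j$, and Lemma \ref{lem:dichotomy} gives $\kk_x\leq F_j$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{thm:fibre}]
We check that $(X,\tau,o)$ is a gauge. Lemma \ref{lem:monotone} gives (G1). For $F=\kk_x$ we have $u_x=0$, so Lemma \ref{lem:dichotomy} gives (G2).

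For $F\in X$, the triangle \eqref{eq:twist} yields a triangle $E\to\tau^{-1}F\to F[1-e]$. If $F$ lies in degrees at least $q$, then $\tau^{-1}F$ lies in degrees at least $\min\{0,q+e-1\}$. Since $e\geq2$, the object $\tau^{-j}F$ lies in non-negative degrees for large $j$. For this object $u_x=0$, so $F\leq\tau^{j+1}o$. This is (G3).

By \eqref{eq:twist} and (E1), $\tau\kk_x$ lies in negative degrees. So $\Hom(\tau\kk_x,\kk_x)=0$, and $\tau o\not\leq o$. Lemma \ref{lem:wrap}, applied to $\tau^{-j-1}o$, gives $g$ with $\tau^{j+1}o\leq go$. Then $go\not\leq\tau^jo$, which is (G4).

Finally, Lemma \ref{lem:dichotomy} applied to $\tau^{-j}go$ is the hypothesis of Proposition \ref{prop:qm}. Propositions \ref{prop:gauge} and \ref{prop:qm} provide the distance and the quasimorphism.
\end{proof}

\subsection{Loops act trivially}
We use McCleary's theorem \cite{McC}: if $N$ is a simply connected finite complex and the algebra $H^*(N;\mathbb F_p)$ is not generated by one element, then the Betti numbers $\dim H^q(\Omega N;\mathbb F_p)$ of the based loop space are unbounded.

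\begin{prop}\label{prop:BS}
Suppose that $H^*(N;\mathbb F_p)$ is not generated by one element for some prime $p$. If $\Pi(g\tL_*)=\Lambda_*$, then $g\Q_x\cong\Q_x$.
\end{prop}

\begin{proof}
The hypothesis excludes $S^2$, so $n\geq3$ and $N\setminus x$ is simply connected. Let $\kk$ be any field and put $F=g\kk_x$. Since $SS^\infty(F)=\Lambda_*$, each $\cH^q(F)$ is constant on $N\setminus x$. Denote its stalk there by $V^q$.

\textbf{First step: the cohomology sheaves.}
Let $f$ be a coordinate function centered at $x$. The microstalk $R\Gamma_{\{f\geq0\}}(F)_x$ is the fibre of the cospecialization morphism from $F_x$ to a nearby stalk. Along a connected smooth conic Lagrangian, the type of a sheaf is constant up to a shift \cite[Section 7.5]{KS}. Applied to the movie of $\Z_x$, this shows that the microstalk of $g\Z_x$ is $\Z[\mu]$ for some $\mu\in\Z$. By extension of scalars, the microstalk of $F$ is $\kk[\mu]$, with the same $\mu$ for all fields.

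The sheaf $\cH^q(F)$ is determined by the linear map $\cH^q(F)_x\to V^q$. By the long exact sequence of the microstalk, all these maps are isomorphisms except one. The exception is either surjective with one-dimensional kernel, in degree $-\mu$, or injective with one-dimensional cokernel, in degree $-\mu-1$. So all the $\cH^q(F)$ are constant except one, and
\begin{equation}\label{eq:shape}
\cH^{-\mu}(F)\cong(\text{constant})\oplus\kk_x\quad\text{or}\quad\cH^{-\mu-1}(F)\cong(\text{constant})\oplus\kk_{N\setminus x}.
\end{equation}

\textbf{Second step: $\mu=0$.}
Take $\kk=\mathbb F_p$. Let $P$ be the derived direct image of the constant sheaf under the path fibration over $N$. Its cohomology sheaves are constant with stalks $H^q(\Omega N;\kk)$, and $R\Gamma(N;P)\cong\kk$. Put $h^q(G)=H^q(N;G\otimes P)$. Then $h^q(\kk_x)=H^q(\Omega N;\kk)$, and $h^q$ vanishes on constant sheaves for $q\neq0$.

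Applying (S1) to truncations of $P$ gives $h^q(F)\cong h^q(\kk_x)$ for all $q$. On the other hand, \eqref{eq:shape} and the triangle $\kk_N\to\kk_x\to\kk_{N\setminus x}[1]$ give $h^q(F)\cong h^{q+\mu}(\kk_x)$ for all large $q$. If $\mu\neq0$, the Betti numbers of $\Omega N$, which are finite, are eventually periodic and hence bounded. This contradicts McCleary's theorem.

\textbf{Third step: conclusion.}
Take $\kk=\Q$, and suppose that some $V^q$ is non-zero. Let $\beta$ be the largest such $q$. Consider the spectral sequence $H^i(N;\cH^q(F))\Rightarrow H^{i+q}(N;F)$, whose limit is $\kk$ in degree $0$. The term in position $(n,\beta)$ is $V^\beta\neq0$. By \eqref{eq:shape} with $\mu=0$, the only term that can be non-zero in a higher row is in position $(0,0)$. So the term in position $(n,\beta)$ either survives or is hit from $(0,0)$. In both cases $n+\beta\leq1$, so $\beta\leq-2$.

The lowest non-zero cohomology sheaf of $F$ therefore lies in some degree $q\leq-2$. It is constant by \eqref{eq:shape}, so $H^q(N;F)\neq0$, a contradiction. Hence $F$ is supported at $x$, and $R\Gamma(N;F)\cong\kk$ gives $F\cong\kk_x$.
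\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{thm:fibre}]
By Proposition \ref{prop:BS}, $\delta$ vanishes on $\Pi^{-1}(\Lambda_*)$. By Proposition \ref{prop:descent}, $\Leg$ admits an unbounded invariant distance and contains no positive loop. A positive loop in $\C$ would induce one in $\Leg$. Finally, if $g\in\uC$ is the class of a loop, then $go=o$, so $\ell(hg)=\ell(h)$ for all $h$. Thus $\ell$ and $\bar\ell$ descend to $\C$.
\end{proof}

\section{Proof of Theorem \ref{thm:bounded}}\label{se:bounded}

Orderability is proved in \cite{CFP} for the zero-section and in \cite[Theorem 1.1]{CN} for the fibre. Let $D$ be an invariant distance on $\uLeg$. We use a displacement argument similar to those of \cite{BIP} and \cite[Section 3]{Arl}.

\begin{lem}\label{lem:disjoint}
Let $y\in\uLeg$, and let $(z_t)$ be a path in $\uLeg$ covering a Legendrian isotopy disjoint from $\Pi(y)$. Then $D(z_0,y)=D(z_1,y)$. In particular $D(z_0,z_1)\leq2D(z_0,y)$.
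\end{lem}

\begin{proof}
Extend the isotopy to a contact isotopy with compact support in $M\setminus\Pi(y)$. Its class fixes $y$ and sends $z_0$ to $z_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
1. Let $(y_c)_{c\in\R}$ be the lift through $y_0=\tL_*$ of the path formed by the $1$-jets of the constant functions $c$. By Lemma \ref{lem:disjoint}, $D(y_0,y_c)=D(y_0,y_1)$ for all $c\geq1$. Any $z\in\uLeg$ is the class of an isotopy with compact trace, and this trace misses $\Pi(y_c)$ for large $c$. Hence $D(\tL_*,z)\leq2D(y_0,y_1)$.

2. Give $N_1\times N_2$ a product metric, and let $\Lambda_*$ be the fibre over $(x_1,x_2)$. Choose points $x_i'\neq x_i$ in $N_i$ and a number $0<\varepsilon<\min_i\dist(x_i,x_i')$. Fix lifts $y_1,y_2\in\uLeg$ of the fibres over $(x_1,x_2')$ and $(x_1',x_2)$. Put $C=2D(\tL_*,y_1)+2D(\tL_*,y_2)$.

For $T>0$, let $g_1,g_2\in\uC$ be generated in time one by the homogeneous Hamiltonians
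\[H_1=\sqrt{T^2|p_1|^2+\varepsilon^2|p_2|^2},\qquad H_2=\sqrt{\varepsilon^2|p_1|^2+T^2|p_2|^2}.\]
The flow of $H_1$ moves the $N_2$-coordinate with speed at most $\varepsilon$. So for $t\in[0,1]$ it keeps $\Lambda_*$ disjoint from $\Pi(y_1)$. Likewise the flow of $H_2$ keeps $\Lambda_*$ disjoint from $\Pi(y_2)$. Put $g=g_1g_2$. Lemma \ref{lem:disjoint} and invariance give
\[D(\tL_*,g^{\pm1}\tL_*)\leq D(\tL_*,g_1\tL_*)+D(\tL_*,g_2\tL_*)\leq C,\]
and $C$ does not depend on $T$.

The functions $H_1$ and $H_2$ Poisson commute, so $g$ is generated by $H_1+H_2\geq T|p|$. Given $h\in\uC$, choose $T$ so large that a Hamiltonian generating $h$ is at most $T|p|$ in absolute value. Comparing Hamiltonians gives $g^{-1}\preceq h\preceq g$ \cite{EP}. If $D$ is compatible, then
\[D(\tL_*,h\tL_*)\leq C+D(g^{-1}\tL_*,h\tL_*)\leq C+D(g^{-1}\tL_*,g\tL_*)\leq3C.\qedhere\]
\end{proof}

\section{Towards a characterization}\label{se:open}

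Orderability is necessary for the existence of an unbounded compatible invariant distance on $\uLeg$, and it is sufficient when $\Leg$ contains a positive loop. When $\Leg$ contains none, both behaviours occur in closed contact manifolds. By the Bott--Samelson theorem \cite{FLS,Dah}, the fibres of $S^*(SU(3)/SO(3))$ and of $S^*(S^2\times S^3)$ lie in no positive loop. The first class admits such a distance and the second does not.

We leave two questions open. First, we do not know whether a closed contact manifold can contain a Legendrian for which $\uLeg$ is orderable and all invariant distances, compatible or not, are bounded. By the proof of Theorem \ref{thm:bounded}, the fibre of a product would be an example if every invariant distance were bounded on the sets $\{y\mid x\preceq y\preceq z\}$ in terms of the distance from $x$ to $z$. Second, we do not know whether Theorem \ref{thm:fibre} has a converse. If $N$ is simply connected and the class of the fibre of $S^*N$ admits an unbounded compatible invariant distance, must $H^*(N;\Q)$ be generated by one element?

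\end{document}
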